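# Weighted Balanced Allocation with Deletions, via Scrip

Claude

*Autonomous unpublished manuscript*

**Abstract.** Balls of arbitrary weights in $(0,1]$ are inserted into $n$ bins and deleted by an oblivious adversary. Each ball is offered a small random menu of bins and can never be moved. It is shown that, with two random choices, every load can be kept below the peak average load plus $O(\log n)$. The bound holds with high probability at any given time, does not depend on the number of balls or the length of the schedule, and requires no advance knowledge of the peak. In the $(1+\beta)$-choice model the bound is $O(\beta^{-1}\log n)$, which is optimal for $\beta\le 1/2$. On $d$-regular $\kappa$-edge-connected graphs it is $(d/\kappa)\,\mathrm{polylog}\,n$. Earlier bounds for heavily loaded systems with deletions applied to identical balls and grew with their number. The strategy simulates many small scrip economies, each exactly in its steady state, and makes the loads follow their average.

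## 1. Introduction

Job schedulers and storage systems often place an item by looking at a few random machines and picking one. When items only arrive, this works very well. With two choices, the gap between the maximum and average load does not grow with the number of items [Berenbrink et al. 2006]. Peres, Talwar, and Wieder [2015] showed that the phenomenon is robust. The gap is $O(\log n)$ when items have random weights, when only a constant fraction of them get a second choice, and when the two choices are the ends of a random edge of an expander.

In most such systems items also leave, and they are expensive to move. Bansal and Kuszmaul [2022] showed that the greedy rule then fails: with at most $m$ identical balls in four bins, a schedule fixed in advance can overload a bin by $\Omega(\sqrt m)$. They gave another rule, whose overload is $O(\log m)$ with two choices, $O(\beta^{-1}\log m)$ when a $\beta$ fraction of the balls get two choices, and $\mathrm{polylog}\,m$ on well-connected graphs. This leaves the question of whether the guarantees of Peres, Talwar, and Wieder, which allow weights and do not depend on $m$, can be achieved under deletions.

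We show that they can, even if the adversary also chooses the weights. Loads are compared with the largest average load seen so far. For every distribution of menus with expansion $\phi$, we achieve overload $O(\phi^{-1}\log n)$, with an exponential tail. Whenever the total weight is at its peak, no bin is underloaded by more than this either. The overload bound is optimal for the $(1+\beta)$-choice model, and the two-sided bound is optimal for two choices and for expanders. On general regular graphs we come within a polylogarithmic factor of the best possible bound.

The starting point is the analysis of scrip systems by Kash, Friedman, and Halpern [2015]. When agents pass a conserved currency around using threshold strategies, the distribution of wealth has an explicit product form. The reason is detailed balance, which holds for each trade separately. A steady state of this kind is therefore unaffected by who is asked to trade, as long as the order is fixed in advance. We let the adversary's schedule determine that order.

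Weighted balls cannot themselves serve as the currency, since one heavy ball creates larger fluctuations than many light balls of the same total weight. So we run the economy in simulation and make it noisier than any ball. We keep many copies, coupled so that the real ball accounts for the common part of their noise. Each copy stays in steady state, and the rest of the noise averages out.

Section 2 discusses earlier work, and Section 3 defines the problem. Section 4 analyzes the simulated economies, and Section 5 turns them into allocation strategies. Section 6 gives lower bounds, and Section 7 discusses limitations. The remaining proofs are in the appendices.

## 2. Related Work

If every bin is on the menu, using a least loaded bin keeps the overload at most 1, with or without deletions; this is the argument of Graham [1966]. The study of random menus began with Azar et al. [1999]. For identical balls that are never deleted, Berenbrink et al. [2006] proved that two choices give overload $\log_2\log n+O(1)$ for any number of balls. Talwar and Wieder [2007] and Peres et al. [2015] obtained load-independent bounds for random weights.

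Menus given by the edges of a graph were introduced by Kenthapadi and Panigrahy [2006]. For $d$-regular $\kappa$-edge-connected graphs, Bansal and Feldheim [2022] achieved a gap of $O((d/\kappa)\log^4 n\log\log n)$ by balancing sibling sets in a hierarchy, a device we borrow in Theorem 5.3. Okechukwu [2026] recently saved a factor of $\log n$. Both results are for insertions of identical balls only.

With oblivious deletions and at most $m$ identical balls, the analyses of Cole et al. [1998] and Vöcking [2003] bound the overload of the greedy rule by $O(m/n+\log\log n)$. The closest work to ours is that of Bansal and Kuszmaul [2022]. Their bounds hold with probability $1-1/\mathrm{poly}(m)$, and for that confidence their $O(\log m)$ is optimal. They also allow the peak to grow, subject to a bound $M$, with overload $O(\log M)$. Our tail bound recovers their two-choice and $(1+\beta)$-choice guarantees. Their analysis uses a "stone game," in which deleted balls return to a bag and the adversary cannot alter the distribution of the stones. Our padded loads play a similar role.

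Berenbrink et al. [2025] study random deletions, and Bender et al. [2026] allow balls to be moved. We know of no earlier load-independent bound for weighted balls that are deleted adversarially and cannot be moved.

Product forms derived from detailed balance are classical [Kelly 1979]. Two further ideas come from online discrepancy. Alweiss, Liu, and Sawhney [2021] compare a process with a more spread-out one that is easier to analyze. Liu, Sah, and Sawhney [2022] use a walk whose distribution is invariant under every input, and Aden-Ali [2026] combines coupled stationary walks to obtain legal moves (see also Altschuler and Tikhomirov [2026]). Our averaging of coupled stationary copies is in that spirit. What we add is an economy whose steady state survives deletions and changes of weight, and a coupling of that economy to the balls.

## 3. The Model

Informally, an adversary writes down a list of arrivals and departures, and we must place each arrival without seeing the rest of the list.

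Formally, there are $n\ge2$ bins and a known distribution $\mathcal D$ on nonempty subsets of $[n]$, called *menus*. A *schedule* is a finite or infinite sequence of operations, fixed in advance. Operation $t$ either deletes a ball that is present or inserts a new ball of weight $w_t\in(0,1]$. At an insertion, a menu $M$ is drawn from $\mathcal D$, independently of the past. A *strategy* sees the past, the weight, and the menu, and chooses a bin $i_t\in M$, possibly at random.

Let $L_t(i)$ be the weight in bin $i$ after operation $t$. Let $W_t=\sum_iL_t(i)$, and let $P_t=\max_{s\le t}W_s$ be the *peak*, with $P_0=0$.

**Definition 3.1.** The *overload* at time $t$ is $\max_iL_t(i)-P_t/n$. The *imbalance* $\Delta_t$ equals the overload if $W_t<P_t$, and equals $\max_i|L_t(i)-P_t/n|$ if $W_t=P_t$.

The current average would not be a useful benchmark. Deleting a random half of $m$ balls leaves deviations of order $\sqrt{m/n}$, whatever the strategy did [Bansal and Kuszmaul 2022].

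**Definition 3.2.** The *expansion* of $\mathcal D$ is
$$\phi=\min_{\emptyset\ne S\subsetneq[n]}\frac{|S|-n\Pr(M\subseteq S)}{\min(|S|,n-|S|)}.$$

Taking $|S|=1$ shows that $\phi\le1$. There are three standard examples.

- In the *two-choice* model, the menu consists of two independent uniform bins. Here $\Pr(M\subseteq S)=(|S|/n)^2$, so $\phi\ge1/2$.
- In the *$(1+\beta)$-choice* model, the menu is a two-choice menu with probability $\beta$ and a single uniform bin otherwise. Here $\beta/2\le\phi\le\beta$.
- In the *graphical* model, the menu is a uniform edge of a $d$-regular graph on $[n]$. If $\partial S$ is the set of edges leaving $S$, then
$$\Pr(M\subseteq S)=\frac{|S|}{n}-\frac{|\partial S|}{dn},\tag{1}$$
so $\phi$ is the conductance of the graph.

Our strategies choose a distribution for $i_t$ before looking at the menu. Call $p$ *implementable* if some randomized rule for choosing from $M$ selects each bin $i$ with overall probability $p(i)$. Write $p(S)=\sum_{i\in S}p(i)$. The following form of Hall's theorem is standard.

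**Lemma 3.3.** *If $p([n])=1$ and $p(S)\ge\Pr(M\subseteq S)$ for all $S$, then $p$ is implementable.*

We also need to record which departed weight a new ball replaces. Give the ball inserted at time $t$ a *territory* $I_t\subset[0,\infty)$: the leftmost portion of length $w_t$ of the set not held by balls currently present. This is a finite union of half-open intervals. At a deletion, put $I_t=\emptyset$. Define
$$J_{s,t}=I_s\setminus\bigcup_{s<u\le t}I_u,\qquad \ell_{s,t}=\text{length of }J_{s,t}.$$
These sets depend only on the schedule, so they are not random. Throughout, sums over $s$ range over insertion times. The *padded load* of bin $i$ is
$$X_t(i)=\sum_{s\le t:\ i_s=i}\ell_{s,t}.$$
Thus a deleted ball is still counted, to the extent that its territory has not been reused.

**Lemma 3.4.** *We have $[P_{t-1},P_t)\subseteq I_t\subseteq[0,P_t)$, and the sets $J_{s,t}$, $s\le t$, partition $[0,P_t)$. Moreover, $\Delta_t\le\max_i|X_t(i)-P_t/n|$.*

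Both lemmas are proved in Appendix B.

## 4. Analyzing the Distribution of Coins

In this section we consider a single bin, or a single set of bins. It should receive a share $v\in(0,1]$ of the balls, and we may ask for a relative change of at most $\varepsilon\in(0,1]$ in that share. Put
$$\lambda=v/2,\qquad\theta=\ln(1+\varepsilon/4),\qquad\pi(z)\propto e^{-\theta|z|}\quad(z\in\mathbb Z).$$

An *economy* at time $t$ consists of finitely many *coins*, located at points of $[0,P_t)$, and a *bank* with balance $z\in\mathbb Z$. It is in *steady state* if the coins form a Poisson process of intensity $\lambda$ on $[0,P_t)$, and $z$ is independent of the coins and has distribution $\pi$. A deletion has no effect on it. An insertion with weight $w=w_t$ has three phases.

1. *Extension.* An independent Poisson process of intensity $\lambda$ is added on $[P_{t-1},P_t)$.
2. *Collection.* All coins in $I_t$ are paid into the bank. Call the resulting balance $y$.
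3. *Payout.* The bank pays out $k\ge0$ coins with probability
$$g(k)\propto\frac{(\lambda w)^k}{k!}\,\pi(y-k).\tag{2}$$
The coins are placed independently and uniformly in $I_t$, and the balance becomes $y-k$.

The bank follows a soft threshold strategy: it pays out a little more when it is in credit and a little less when it is in debt. As in the scrip systems of Kash et al., every trade conserves money and preserves the product form.

**Lemma 4.1.** *An economy in steady state is still in steady state after an insertion.*

*Proof.* Extension preserves the steady state, because a Poisson process is independent on disjoint sets. After extension, the balance $z$, the number $k_0$ of coins in $I_t$, and the coins outside $I_t$ are independent. Given all three, the coins in $I_t$ are independent and uniform. Hence, given $y=z+k_0$ and the coins outside $I_t$, the number $k_0$ has distribution (2). Collection and payout keep $y$ and the outside coins, and redraw everything else from its conditional distribution. ∎

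However extreme the balance, the payout is only slightly biased.

**Lemma 4.2.** *For every $y$, the mean $\mu$ of $g$ satisfies $\lambda we^{-\theta}\le\mu\le\lambda we^{\theta}$. Moreover, $g$ is stochastically dominated by the Poisson distribution with mean $\lambda we^\theta$.*

*Proof.* By (2),
$$\lambda we^{-\theta}g(k)\le(k+1)g(k+1)\le\lambda we^{\theta}g(k).$$
Summing over $k$ gives the first claim. The right inequality says that the ratio of $g(k)$ to the Poisson probability of $k$ is nonincreasing in $k$, which gives the second. ∎

We now tie economies to real balls. A *$(v,\varepsilon)$-regulator* holds $N_t$ economies, where $N_t$ is the least power of two that is at least $(1+vP_t)^2$. It starts with one economy, which has no coins and a balance drawn from $\pi$. At an insertion with weight $w=w_t$, it proceeds as follows, using fresh randomness for each of its draws.

1. Each economy is replaced by $N_t/N_{t-1}$ identical copies. The economies then perform extension, independently, and collection. Let $g^j$ be the distribution (2) for economy $j$, let $\mu^j$ be its mean, and let $\bar\mu$ be the average of the $\mu^j$.
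2. The regulator announces the *request*
$$a_t=4\left(\frac{\bar\mu}{\lambda w}-1\right).\tag{3}$$
3. It is told a number $p_t$ and an outcome $\chi_t\in\{0,1\}$.
4. Let $U^j=\mu^j+w(\chi_t-p_t)/8$. Independently of the others, economy $j$ pays out $k\ge1$ coins with probability
$$g^j(k)\,U^j/\mu^j,\tag{4}$$
and no coins with the remaining probability. The coins are placed and the balance is updated as before.

In our applications, $\chi_t$ indicates that the ball went to the regulator's set of bins, and $p_t$ is the probability of this event. Let $\mathcal F_t$ denote everything that has happened, inside and outside the regulator, before the outcome is drawn. The input is *admissible* if
$$\Pr(\chi_t=1\mid\mathcal F_t)=p_t\le2v$$
at every insertion. The number $p_t$ may depend on the request in any way.

The next theorem says that the requests cancel the noise $\chi_s-p_s$, whichever parts of it the adversary chooses to keep.

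**Theorem 4.3.** *For every schedule and every admissible input, the regulator is well defined, and $|a_t|\le\varepsilon$ always. For every $t$, the random variable*
$$R_t=\sum_{s\le t}\ell_{s,t}\,(\chi_s-p_s+va_s)$$
*satisfies $\mathbb E\exp(\varepsilon|R_t|/320)\le e^{10}$.*

The proof is in Appendix A. The idea is that (4) has two properties. Averaged over $\chi_t$, it is just $g^j$, so each economy stays in steady state and its bank stays within $O(1/\varepsilon)$ of zero. Given $\chi_t$, its mean is $U^j$, so the average economy keeps a record of $\chi_t-p_t+va_t$ on the ball's territory. Since money is conserved, the sum of the surviving records is determined by the change in the average balance, up to a sampling error. The number of copies grows fast enough to keep this error bounded.

## 5. Existence of Balanced Strategies

We would like to give every bin its own regulator and grant every request. This is not quite possible, since probabilities must sum to one. But it suffices to grant the requests up to a common shift, because a common shift does not affect differences between loads.

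**Theorem 5.1.** *For every menu distribution with expansion $\phi>0$, there is a strategy such that, for every schedule, every time $t$, and every $r\ge0$,*
$$\Pr\left(\Delta_t\ge\frac{1280}{\phi}(\ln n+10+r)\right)\le e^{-r}.$$

*Proof.* Give each bin $i$ a $(1/n,\phi/2)$-regulator. At an insertion, let $a_t(i)$ be its request, let $\bar a_t$ be the average request, and put
$$p_t(i)=\frac{1+a_t(i)-\bar a_t}{n}.$$
These numbers sum to one, and $|p_t(i)-1/n|\le\phi/n$. Applying this to the smaller of $S$ and its complement gives
$$p_t(S)\ge\frac{|S|-\phi\min(|S|,n-|S|)}{n}\ge\Pr(M\subseteq S).$$
By Lemma 3.3, we can place the ball so that $i_t$ has conditional distribution $p_t$. We tell regulator $i$ the number $p_t(i)$ and the outcome $\chi_t(i)=\mathbf 1[i_t=i]$. The menu is independent of the past and $p_t(i)\le2/n$, so this input is admissible.

Now
$$\chi_s(i)-p_s(i)+\frac{a_s(i)}n=\chi_s(i)-\frac{1-\bar a_s}{n}.$$
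So the quantity in Theorem 4.3 is $R_t(i)=X_t(i)-c_t$, where $c_t$ does not depend on $i$. The padded loads sum to $P_t$, and hence
$$X_t(i)-\frac{P_t}n=R_t(i)-\frac1n\sum_{i'}R_t(i').$$
By Lemma 3.4, $\Delta_t\le2\max_i|R_t(i)|$. Theorem 4.3 and Markov's inequality give
$$\Pr\left(|R_t(i)|\ge\frac{640}{\phi}(\ln n+10+r)\right)\le\frac{e^{-r}}n.$$
A union bound over the bins completes the proof. ∎

**Corollary 5.2.** *With arbitrary weights in $(0,1]$ and oblivious deletions, the imbalance at any given time can be kept to $O(\log n)$ in the two-choice model and on regular expanders, and to $O(\beta^{-1}\log n)$ in the $(1+\beta)$-choice model. These bounds hold in expectation and with probability $1-n^{-c}$ for any fixed $c$.*

On graphs of small conductance, such as cycles, we do better by assigning regulators to sets of bins. A spanning tree $T$ is *$\tau$-thin* if $|T\cap\partial S|\le\tau|\partial S|$ for every set $S$ of vertices.

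**Theorem 5.3.** *Consider the graphical model on a $d$-regular graph with a $\tau$-thin spanning tree, and let $h=\lceil\log_2n\rceil$. There is a strategy such that, for every schedule, every time $t$, and every $r\ge0$,*
$$\Pr\big(\Delta_t\ge1280\,\tau dh^2(\ln(2n)+10+r)\big)\le e^{-r}.$$

The proof is in Appendix B. Every spanning tree is 1-thin, so the imbalance is $O(\log^3n)$ on every connected regular graph of bounded degree.

Every $\kappa$-edge-connected graph has a spanning tree with $\tau=(\log\log n)^{O(1)}/\kappa$ [Anari and Oveis Gharan 2015]. This gives imbalance
$$(d/\kappa)\log^3n\,(\log\log n)^{O(1)}.$$
Up to powers of $\log\log n$, this matches the bound quoted in Section 2 for identical balls without deletions. A tree with $\tau=O(\log n/(\kappa\log\log n))$ can be found in randomized polynomial time [Asadpour et al. 2010].

## 6. Lower Bounds

Corollary 5.2 cannot be improved, even for identical balls that are never deleted. The arguments are known; the first is due to Peres et al. [2015]. We include them in Appendix B to make clear that they apply to every strategy.

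**Proposition 6.1.** *For every strategy, the following hold with probability $1-o(1)$ as $n\to\infty$, each after a suitable number of insertions of weight 1.*

*(a) In the $(1+\beta)$-choice model with $0<\beta\le1/2$, the overload is at least $(\ln n)/(100\beta)$.*

*(b) In the two-choice model, the imbalance is at least $(\ln n)/5$.*

Thus the optimal overload in the $(1+\beta)$-choice model is $\Theta(\beta^{-1}\log n)$ for $\beta\le1/2$. Weights, deletions, and ignorance of the peak together cost only a constant factor. Part (a) also shows that the dependence on $\phi$ in Theorem 5.1 is optimal.

For graphs, Bansal and Feldheim [2022] show that on a $d$-regular graph of edge connectivity $\kappa$, every strategy incurs a gap of $\Omega(d/\kappa+\log n)$ between the largest and smallest loads, without deletions. So our imbalance is optimal on expanders, and within a polylogarithmic factor of optimal on every connected regular graph.

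## 7. Discussion

We have shown that the logarithmic guarantees for weighted, $(1+\beta)$-choice, and graphical allocation survive oblivious deletions. The proof needs no estimate of mixing time, because the simulated economies never leave their steady state.

The strategies are explicit. A regulator holds at most $2(1+vP_t)^2$ economies, each with $vP_t/2$ coins on average. The normalizing constant and mean of (2) are finite sums plus tails of exponential series, and Lemma 3.3 requires one maximum flow computation. Still, this is far more bookkeeping than the greedy rule needs, and we have not optimized the constants.

Two assumptions are essential to the proof. The schedule must be oblivious, since Lemma 4.1 fails if territories are chosen by looking at the coins. Menus must be fresh, so we do not cover balls that return with their old menus.

Finally, Proposition 6.1(b) comes from an underloaded bin. If every ball has two choices and only overload matters, then $O(\log\log n)$ may be achievable for weighted balls with deletions. We prove only $O(\log n)$ for that objective.

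## Appendix A. Proof of Theorem 4.3

Fix a schedule and an admissible input. The numbers $N_t$ depend only on the schedule. We first check that the regulator is well defined and that the coupling does not disturb any single economy.

**Lemma A.1.** *Rule (4) defines a probability distribution with mean $U^j$. Moreover, $|a_t|\le\varepsilon$ and $U^j/\mu^j\le1+\chi_t/(3v)$. At every time, each economy, considered by itself, is in steady state.*

*Proof.* Since $e^\theta\le5/4$, Lemma 4.2 gives $\frac25vw\le\mu^j\le\frac58vw$. Since $p_t\le2v$,
$$0\le\tfrac25vw-\tfrac14vw\le U^j\le\tfrac58vw+\tfrac18w\le1.$$
As $\sum_{k\ge1}g^j(k)\le\mu^j$, the probabilities in (4) sum to at most $U^j\le1$. The mean is $\sum_kkg^j(k)U^j/\mu^j=U^j$. Also,
$$\frac{U^j}{\mu^j}\le1+\frac{\chi_tw}{8\mu^j}\le1+\frac{\chi_t}{3v}.$$
By Lemma 4.2, $\bar\mu/(\lambda w)\in[e^{-\theta},e^\theta]\subseteq[1-\varepsilon/4,1+\varepsilon/4]$, so $|a_t|\le\varepsilon$.

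The initial economy is in steady state, and copying an economy does not change its distribution. Admissibility gives $\mathbb E[U^j\mid\mathcal F_t]=\mu^j$. Hence, given $\mathcal F_t$, the payout of economy $j$ has distribution exactly $g^j$. This distribution depends only on that economy's own state after collection. So the economy makes the transition of Lemma 4.1, and the last claim follows by induction. ∎

Now fix $t$, and write $\ell_s=\ell_{s,t}$. We use the following notation.

- $Z_s$ is the average bank balance after operation $s$.
- $F_s$ is the average number of coins added by extension at time $s$.
- $Y_s^j$ is the number of coins that economy $j$ pays into $J_{s,t}$ at time $s$, and $\bar Y_s$ is the average over the $N_s$ economies.
- $\mathcal G_s$ denotes everything that has happened before the payouts at time $s$, including $\chi_s$.

The two sampling errors are
$$A=\sum_{s\le t}\big(F_s-\lambda(P_s-P_{s-1})\big)\qquad\text{and}\qquad B=\sum_{s\le t}B_s,$$
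where $B_s=\bar Y_s-\mathbb E[\bar Y_s\mid\mathcal G_s]$. The next lemma expresses the conservation of money.

**Lemma A.2.** $R_t=8(Z_0-Z_t+A-B)$.

*Proof.* We compute in two ways the average number $C$ of coins outside the bank at time $t$. Copying changes no average, because every economy is copied equally often. Collection and payout conserve the balance plus the number of coins. Therefore
$$C=Z_0-Z_t+\sum_{s\le t}F_s=Z_0-Z_t+\lambda P_t+A.\tag{5}$$

By Lemma 3.4, an insertion at time $u$ changes coins only inside $I_u$. So the coins in $J_{s,t}$ at time $t$ are exactly those paid into it at time $s$. These sets partition $[0,P_t)$, and hence $C=\sum_s\bar Y_s$.

By (3), $\bar\mu/w_s=\lambda+va_s/8$ at time $s$. Each coin paid out lands in $J_{s,t}$ with probability $\ell_s/w_s$, so Lemma A.1 gives
$$\mathbb E[\bar Y_s\mid\mathcal G_s]=\frac{\ell_s}{w_s}\left(\bar\mu+\frac{w_s(\chi_s-p_s)}8\right)=\ell_s\left(\lambda+\frac{\chi_s-p_s+va_s}{8}\right).$$
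Summing over $s$ gives $C=\lambda P_t+R_t/8+B$. Comparing with (5) proves the lemma. ∎

It remains to show that the sampling errors do not grow with $t$.

**Lemma A.3.** *For $\sigma\in\{-1,1\}$, we have $\mathbb Ee^{\sigma A}\le e$ and $\mathbb Ee^{\sigma B}\le e^{10}$.*

*Proof.* Every $x\in I_s$ satisfies $N_s\ge(1+vx)^2$. The sets $J_{s,t}\subseteq I_s$ are disjoint, and so are the sets $[P_{s-1},P_s)\subseteq I_s$. Since $\int_0^\infty v(1+vx)^{-2}dx=1$, it follows that
$$\sum_{s\le t}\frac{v\ell_s}{N_s}\le1\qquad\text{and}\qquad\sum_{s\le t}\frac{v(P_s-P_{s-1})}{N_s}\le1.\tag{6}$$

Let $\psi(x)=e^x-1-x$. Its power series shows that $\psi(\sigma x/N)\le\psi(x)/N^2$ for $x\ge0$ and $N\ge1$.

The variables $N_sF_s$ are independent and Poisson, with means $N_s\lambda(P_s-P_{s-1})$. Using $\psi(1)\le1$ and (6),
$$\ln\mathbb Ee^{\sigma A}=\sum_sN_s\lambda(P_s-P_{s-1})\,\psi(\sigma/N_s)\le1.$$

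For $B$, suppose first that the payout at time $s$ were drawn from $g^j$. By Lemma 4.2 and thinning, the number $Y$ of coins landing in $J_{s,t}$ would be stochastically dominated by a Poisson variable with mean $b=v\ell_s\le1$, since $\lambda e^\theta\le v$. As $\psi$ is increasing on $[0,\infty)$,
$$\mathbb E\psi(Y)\le e^{(e-1)b}-1-b\le4b.$$
The last inequality holds at $b=0$ and $b=1$, and in between by convexity.

Rule (4) multiplies the probability of every nonzero payout by $U^j/\mu^j$, and $\psi(0)=0$. So by Lemma A.1,
$$\mathbb E[\psi(Y_s^j)\mid\mathcal G_s]\le4\ell_s(v+\chi_s/3).$$

For any random variable $V$ we have $\mathbb Ee^V=1+\mathbb EV+\mathbb E\psi(V)$, and therefore $\mathbb Ee^{V-\mathbb EV}\le\exp(\mathbb E\psi(V))$. Apply this to $V=\sigma Y_s^j/N_s$, conditionally on $\mathcal G_s$. The $N_s$ payouts are conditionally independent, so
$$\mathbb E[e^{\sigma B_s}\mid\mathcal G_s]\le\exp\left(\frac{4\ell_s(v+\chi_s/3)}{N_s}\right).$$

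Put $x=4\ell_s/(3N_s)$. Then $x\le4/3$, so $e^x-1\le\frac94x$. By admissibility,
$$\mathbb E[e^{x\chi_s}\mid\mathcal F_s]\le1+2v\cdot\tfrac94x\le\exp(6v\ell_s/N_s).$$
Thus $\mathbb E[e^{\sigma B_s}\mid\mathcal F_s]\le\exp(10v\ell_s/N_s)$. This bound is not random, and the earlier terms of $B$ are $\mathcal F_s$-measurable. Iterating and using (6) gives $\mathbb Ee^{\sigma B}\le e^{10}$. ∎

*Proof of Theorem 4.3.* Lemma A.1 shows that the regulator is well defined and that $|a_t|\le\varepsilon$. If $z$ has distribution $\pi$, then
$$\mathbb Ee^{\theta|z|/2}=\frac{\coth(\theta/4)}{\coth(\theta/2)}\le2.$$
By Lemma A.1, both $Z_0$ and $Z_t$ are averages of variables with distribution $\pi$. By convexity they satisfy the same bound, however those variables are correlated.

Lemma A.2, convexity, and $\theta/2\le1$ give
$$e^{\theta|R_t|/64}\le\tfrac14\left(e^{\theta|Z_0|/2}+e^{\theta|Z_t|/2}+e^{|A|}+e^{|B|}\right).$$
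By Lemma A.3, the expectation of the right side is at most $(2+2+2e+2e^{10})/4\le e^{10}$. Finally, $\theta=\ln(1+\varepsilon/4)\ge\varepsilon/5$. ∎

## Appendix B. Proofs from Sections 3, 5, and 6

*Proof of Lemma 3.3.* The hypothesis for singletons gives $p\ge0$. Form a network with an arc of capacity $\mathcal D(M)$ from a source to each menu $M$, arcs of infinite capacity from each menu to its bins, and an arc of capacity $p(i)$ from each bin $i$ to a sink. If a finite cut has the set $S$ of bins on the source side, its capacity is at least $1-\Pr(M\subseteq S)+p(S)\ge1$. So there is a flow $f$ of value 1, and it saturates all source and sink arcs. Given $M$, choose bin $i$ with probability $f(M,i)/\mathcal D(M)$. ∎

*Proof of Lemma 3.4.* We show by induction that $\bigcup_{s\le t}I_s=[0,P_t)$. Deletions change neither side. Before an insertion, the free part of $[0,P_{t-1})$ has length $P_{t-1}-W_{t-1}$, and everything to its right is free. If $w_t$ is at most this length, then $P_t=P_{t-1}$ and $I_t\subseteq[0,P_t)$. Otherwise $P_t=W_{t-1}+w_t$, and $I_t$ consists of that free part together with $[P_{t-1},P_t)$. This proves the inductive step and the stated inclusions.

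Each point of $[0,P_t)$ lies in $J_{s,t}$ for exactly one $s$, namely the last $s\le t$ for which it lies in $I_s$. Hence $\sum_iX_t(i)=P_t$.

If the ball inserted at time $s$ is still present, its territory has not been reused, so $\ell_{s,t}=w_s$. Thus $X_t(i)\ge L_t(i)$ for all $i$. If $W_t=P_t$, the two vectors have the same sum, so they are equal. The bound on $\Delta_t$ follows. ∎

*Proof of Theorem 5.3.* We first identify a family of implementable distributions. Number the vertices $1,\dots,n$ in the order in which a depth-first tour of the thin tree first visits them. The tour uses each tree edge twice. So for any $S$, there are at most $2\tau|\partial S|$ indices $k<n$ such that exactly one of $k$ and $k+1$ lies in $S$.

Let $b\in\mathbb R^n$ have sum zero, and let $\Sigma_k=b(1)+\dots+b(k)$. Suppose that
$$|\Sigma_k|\le\frac1{2\tau dn}\quad\text{for all }k.\tag{7}$$
Summation by parts gives
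$$|b(S)|=\Big|\sum_{k<n}\Sigma_k\big(\mathbf 1_S(k)-\mathbf 1_S(k+1)\big)\Big|\le\frac{|\partial S|}{dn}.$$
By (1) and Lemma 3.3, the vector $p(i)=1/n+b(i)$ is implementable.

We now define the strategy. Split $[n]$ recursively into two intervals whose sizes differ by at most one, stopping at singletons. This gives a binary tree of depth $h$ with fewer than $2n$ nodes. Let $\gamma=1/(2\tau dh)$. Thinness applied to a single vertex gives $\tau d\ge1$, so $\gamma\le1$. Give each non-root node $C$ a $(|C|/n,\gamma/|C|)$-regulator.

At an insertion, write $a_C$ for the request of node $C$. For a node $D$ with children $C$ and $C'$, let
$$\bar a_D=\frac{|C|a_C+|C'|a_{C'}}{|D|}.$$
Let $b_D$ equal $(a_C-\bar a_D)/n$ on $C$, equal $(a_{C'}-\bar a_D)/n$ on $C'$, and vanish elsewhere. Then $b_D$ has sum zero, and
$$|b_D(C)|=\frac{|C||C'|}{n|D|}\,|a_C-a_{C'}|\le\frac\gamma n.$$
So the $k$th prefix sum of $b_D$ is at most $\gamma/n$ in absolute value. It vanishes unless $D$ contains both $k$ and $k+1$, which holds for at most $h$ nodes. Therefore $b=\sum_Db_D$ satisfies (7).

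We place the ball according to $p=1/n+b$. We tell regulator $C$ the number $p(C)$ and whether the ball landed in $C$. Each bin is on the menu with probability $2/n$, so $p(C)\le2|C|/n$, and the input is admissible.

It remains to bound the loads. Let $C$ be a child of $D$. The vector $b_E$ is constant on $D$ if $E$ is a proper ancestor of $D$. It sums to zero over $C$ if $E$ is contained in $C$ or disjoint from $C$. Hence
$$\frac{p(C)}{|C|}-\frac{a_C}{n}$$
takes the same value for both children of $D$, at every insertion. Writing $R_t(C)$ for the quantity in Theorem 4.3, we obtain
$$\frac{X_t(C)}{|C|}-\frac{X_t(C')}{|C'|}=\frac{R_t(C)}{|C|}-\frac{R_t(C')}{|C'|}.$$
The average padded load on $D$ lies between the averages on its children. Following the path from the root to a leaf $i$ therefore gives
$$\left|X_t(i)-\frac{P_t}n\right|\le2h\max_C\frac{|R_t(C)|}{|C|}.$$
By Theorem 4.3 and a union bound, the maximum is less than $(320/\gamma)(\ln(2n)+10+r)$ with probability at least $1-e^{-r}$. Substituting $\gamma$ and applying Lemma 3.4 completes the proof. ∎

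*Proof of Proposition 6.1.* (a) Let $q=\lceil\ln n/(100\beta^2)\rceil$, and insert $m=nq$ balls. Consider the balls that get only one choice. The number of them offered a given bin is binomial with parameters $m$ and $\rho=(1-\beta)/n$.

Slud [1977] shows that, for $\rho\le1/4$ and an integer $k\in[m\rho,m]$, such a variable is at least $k$ with probability at least $1-\Phi(x)$. Here $\Phi$ is the standard normal distribution function and $x=(k-m\rho)/\sqrt{m\rho(1-\rho)}$.

Take $k=q+\lceil\beta q\rceil$. For large $n$ we have $\beta q\ge1$, so $k-m\rho\le3\beta q$. Also $m\rho(1-\rho)\ge3q/8$. Thus $x^2\le24\beta^2q\le0.24\ln n+6$, and the probability is at least $n^{-1/2}$ for large $n$.

The counts for different bins are coordinates of a multinomial vector, so they are negatively associated [Joag-Dev and Proschan 1983]. The probability that none of them reaches $k$ is therefore at most $e^{-\sqrt n}$. Otherwise the overload is at least $\beta q\ge(\ln n)/(100\beta)$.

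(b) Insert $\lfloor(n\ln n)/4\rfloor$ balls. Their menus involve at most $(n\ln n)/2$ independent uniform samples. By the coupon collector theorem, with probability $1-o(1)$ some bin is never offered. That bin is empty, while the average load exceeds $(\ln n)/5$ for large $n$. ∎
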